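\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Mm}{\mathcal M^-_{\lambda,\Lambda}}
\newcommand{\Mp}{\mathcal M^+_{\lambda,\Lambda}}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[The optimal exponent in $W^{2,\varepsilon}$ estimates]{The optimal exponent in $W^{2,\varepsilon}$ estimates for viscosity supersolutions of fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal exponent in the $W^{2,\e}$ estimate for viscosity supersolutions of uniformly elliptic equations, in every dimension $n$ and for every ellipticity ratio $\kappa$. We prove the weak type estimate at this exponent and construct a supersolution which saturates it. The exponent is asymptotic to $n(n-1)^n\kappa^{1-n}$ as $\kappa\to\infty$. This proves a conjecture of Mooney and rules out, for $n\ge3$, the linear decay predicted by Armstrong, Silvestre and Smart. For $n\geq 3$ and large $\kappa$ we also find the optimal exponent for solutions, which is asymptotically twice as large.
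\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

In this paper, we find the largest $\e$ for which the $W^{2,\e}$ estimate holds for viscosity supersolutions of fully nonlinear, uniformly elliptic equations.

Estimates of this kind go back to Lin \cite{Lin} for linear equations with measurable coefficients; see Caffarelli and Cabr\'e \cite{CC} for viscosity solutions. The size of $\e$ became important with the work of Armstrong, Silvestre and Smart \cite{ASS}. They showed that a solution of $F(D^2u)=0$, with $F$ uniformly elliptic and $C^1$, is $C^{2,\alpha}$ outside a closed set of dimension at most $n-\e$.

We fix some notation. Let $n\ge2$, $0<\lambda\le\Lambda$ and $\kappa=\Lambda/\lambda$. Let $\mathcal S_n$ be the space of symmetric $n\times n$ matrices, $I$ the identity matrix, and $\sigma_i(M)$ the $i$th elementary symmetric function of the eigenvalues of $M$, with $\sigma_0=1$. The Pucci operators are
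\[
\Mm(M)=\inf_{\lambda I\le A\le\Lambda I}\trace(AM),\qquad \Mp(M)=-\Mm(-M).
\]
A \emph{supersolution} is a continuous function with $\Mm(D^2u)\le0$ in the viscosity sense. We call $u$ a \emph{solution} if both $u$ and $-u$ are supersolutions. We write $B_r\subset\R^n$ for the ball of radius $r$ centered at $0$, and $|E|$ for Lebesgue measure.

\begin{defn}
For $u\in C(B_1)$ and $t>0$, let $G^-_t(u)$ be the set of $x\in B_1$ for which some $q\in\R^n$ satisfies
\begin{equation}\label{touch}
u(z)\ge u(x)+q\cdot(z-x)-\frac t2|z-x|^2\quad\text{for all }z\in B_1.
\end{equation}
Let $A^-_t(u)=B_1\setminus G^-_t(u)$ and $\underline\Theta(u)(x)=\inf\{t>0:x\in G_t^-(u)\}$.
\end{defn}

Thus $A_t^-(u)=\{\underline\Theta(u)>t\}$. The $W^{2,\e}$ estimate asserts that bounded supersolutions in $B_1$ satisfy
\begin{equation}\label{w2e}
|A_t^-(u)\cap B_{1/2}|\le C(n,\kappa)\Big(\frac{\sup_{B_1}|u|}{t}\Big)^{\e}\quad\text{for all }t>0.
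\end{equation}

It was conjectured in \cite{ASS} that the optimal exponent is $2/(\kappa+1)$. Le \cite{Le} gave the first polynomial lower bounds: $\e\ge c(n)\kappa^{-n-1}$ in general, and $\e\geq c(n)\kappa^{-n}$ for strong supersolutions of linear equations. Mooney \cite{Mo} improved these to $c(n)\kappa^{1-n}$, and conjectured that this order is optimal in every dimension. Nascimento and Teixeira \cite{NT1,NT2} improved the constants. They also proved the upper bound $\e\le n/((n-1)\kappa+1)$, which is less than $2/(\kappa+1)$ if $n\ge3$ and $\kappa>1$, but still decays linearly.

The closest work to ours is their recent paper \cite{NT3}, where the following numbers were introduced. Let $\kappa>1$. For $1\le j\le n-1$, put
\[
\alpha_j=\frac{j\kappa}{n-j},\qquad N_j=\diag(\underbrace{-1,\dots,-1}_{j},\underbrace{\alpha_j,\dots,\alpha_j}_{n-j}),
\]
and
\[
P_j(s)=\begin{cases}(1-s)^j(1+\alpha_js)^{n-j}&\text{if }-1/\alpha_j\le s\le1,\\ 0&\text{otherwise.}\end{cases}
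\]
Let $\e_j$ be the unique root in $(0,1)$ of
\begin{equation}\label{ej}
\int_0^\infty\frac{1-P_j(s)}{s^{1+\e}}\,ds=0,\qquad\text{that is,}\qquad\sum_{i=0}^n\frac{\sigma_i(N_j)}{\e-i}=0,
\end{equation}
and set
\[
\e_*=\e_*(n,\kappa)=\min_{1\le j\le n-1}\e_j.
\]
It is proved in \cite{NT3} that $\underline\Theta(u)\in L^\e(B_{1/2})$, with an estimate, for every $\e<\e_*$. Since $\e_{n-1}=n/((n-1)\kappa+1)$, this identifies the threshold when the minimum is attained at $j=n-1$. This is the case for $n=2$, and for $n=3$ with $\kappa\le4$. For $n\ge3$ and large $\kappa$, the known lower and upper bounds remained of orders $\kappa^{1-n}$ and $\kappa^{-1}$.

Our main theorem closes this gap in all cases and includes the endpoint.

\begin{thm}\label{main}
Let $n\ge2$ and $\lambda<\Lambda$.
\begin{enumerate}
\item[(i)] Every bounded supersolution $u$ in $B_1$ satisfies
\[
|A_t^-(u)\cap B_{1/2}|\le\frac{|B_1|}{1-\e_*}\Big(\frac{8n\sup_{B_1}|u|}{t}\Big)^{\e_*}\quad\text{for all }t>0.
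\]
If $\e_*<1/2$, then also $|A_t^-(u)|\le\frac{|B_1|}{1-2\e_*}\big(4n^2\sup_{B_1}|u|/t\big)^{\e_*}$.
\item[(ii)] There are a supersolution $u\in C^1(\overline B_1)$ and a constant $c>0$ such that
\[
|A_t^-(u)\cap B_{1/2}|\ge c\,t^{-\e_*}\quad\text{for all }t\ge1.
\]
In particular, $\underline\Theta(u)\notin L^{\e_*}(B_{1/2})$.
\end{enumerate}
Hence \eqref{w2e} holds if and only if $\e\le\e_*$. No larger exponent is possible even for smooth functions satisfying $a^{ik}u_{ik}\le0$ with smooth coefficients $\lambda I\le(a^{ik})\le\Lambda I$.
\end{thm}

Thus the exponent is the same in the viscosity and linear settings considered in \cite{Le}. For $\kappa=1$, see Remark \ref{laplace}.

\begin{cor}\label{values}
The optimal exponent in \eqref{w2e} has the following properties.
\begin{enumerate}
\item[(i)] $\e_*(2,\kappa)=2/(\kappa+1)$, and
\[
\e_*(3,\kappa)=\frac3{2\kappa+1}\quad\text{if }\kappa\le4,\qquad
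\e_*(3,\kappa)=\frac{\kappa+10-\sqrt{\kappa^2+20\kappa+4}}{2(\kappa+2)}\quad\text{if }\kappa\ge4.
\]
\item[(ii)] For fixed $n$, $\displaystyle\lim_{\kappa\to\infty}\kappa^{n-1}\e_*=n(n-1)^n$.
\item[(iii)] For fixed $\kappa>1$, $\displaystyle\lim_{n\to\infty}\e_*^{-1/n}=\frac{(\kappa-1)\kappa^{1/(\kappa-1)}}{e\log\kappa}>1$.
\end{enumerate}
\end{cor}

Part (ii) proves Mooney's conjecture. By (iii), the optimal exponent is exponentially small in the dimension whenever $\lambda<\Lambda$.

Lin's theorem concerns solutions, and so does the application in \cite{ASS}, where \eqref{w2e} is used for the first derivatives of $u$. One may hope for a much better exponent in this class when $n\ge3$, as happens in the plane. On the other hand, Le, Sun and Tran \cite{LST} showed that even interior $W^{1,1}$ estimates can fail in dimension three. We prove that for large $\kappa$ the gain is asymptotically a factor of two.

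\begin{thm}\label{sol}
For $n\ge3$ there is $\kappa_0(n)$ such that the following holds for $\kappa\ge\kappa_0(n)$. The equation
\begin{equation}\label{pstar}
\int_{\R}\frac{1-P_1(s)}{|s|^{1+p}}\,ds=0
\end{equation}
has a unique root $p_*\in(0,1)$, and $p_*/\e_*\to2$ as $\kappa\to\infty$. Moreover:
\begin{enumerate}
\item[(i)] Every bounded solution $u$ in $B_1$ satisfies
\[
|A_t^-(u)\cup A_t^-(-u)|\le C(n,\kappa)\Big(\frac{\sup_{B_1}|u|}t\Big)^{p_*}\quad\text{for all }t>0.
\]
\item[(ii)] There are a solution $u\in C^1(\overline B_1)$ and $c>0$ with $|A_t^-(u)\cap B_{1/2}|\ge c\,t^{-p_*}$ for all $t\ge1$.
\end{enumerate}
No exponent larger than $p_*$ is possible even for smooth solutions of $a^{ik}u_{ik}=0$ with smooth coefficients $\lambda I\le(a^{ik})\le\Lambda I$.
\end{thm}

We do not determine the optimal exponent for solutions when $\kappa<\kappa_0(n)$.

Let us describe the proofs. For the estimates we slide paraboloids and use the area formula, as in \cite{Sa,Le,Mo}. The truncation by a concave paraboloid is taken from \cite{Mo}. The bound of the Jacobian by $P_j$ and the integration over the opening $t$ are due to \cite{NT3}. We use all vertices at once and integrate over $0<t<T$ only. Since $1-P_j$ changes sign exactly once, the contact points contribute with a favorable sign even for $\e=\e_*$, and the weak type estimate follows.

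The examples are staircase laminates in the sense of Faraco \cite{Fa}; see also \cite{AFS}. The diagonal entries of the Hessian perform martingales which take the values $-k$ and $\alpha_jk$ at scale $k$, and we stop when only $j$ entries are negative. For $j=1$ this requires $n-1$ entries to be positive simultaneously. Each of them is positive with probability of order $1/\kappa$, which explains the power $\kappa^{1-n}$. The exact rate is read off from the function $H_\e$ in \eqref{H}. Chen, Trudinger and Wang \cite{CTW} used a function of the same form, and laminates stopped according to the number of negative entries, to find the sharp exponent in the Aleksandrov--Bakelman--Pucci estimate. Functions of this type are related to \v Sver\'ak's quasiconvex functions \cite{Sv} and to the Burkholder function; see \cite{Gu,MTY}.

Section \ref{meas_sec} contains the measure estimate and the properties of the exponents. The laminates are built in Section \ref{lam_sec}. The main results are proved in Section \ref{pf_sec}.

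\section{Measure estimate and the critical exponents}\label{meas_sec}

Our first lemma bounds the measure of the vertices of touching paraboloids by an integral over the contact set. It will be important that the Hessian in this integral does not depend on the opening.

\begin{lem}[Measure estimate]\label{meas}
Let $v$ be a bounded supersolution in $B_1$, and let $G=\bigcup_{t>0}G_t^-(v)$.
\begin{enumerate}
\item[(i)] For $x\in G$, the slope $q=q_v(x)$ in \eqref{touch} is unique and independent of $t$.
\item[(ii)] At almost every $x\in G$, the map $q_v$ has an approximate differential $M_v(x)\in\mathcal S_n$. It satisfies $\Mm(M_v(x))\le0$, and $I+M_v(x)/t\ge0$ for every $t$ such that $x\in G_t^-(v)$.
\item[(iii)] Put $d_v(x,t)=\det(I+M_v(x)/t)$ if $x\in G_t^-(v)$, and $d_v(x,t)=0$ otherwise. Let $V_t$ be the set of $y\in\R^n$ for which $v+\frac t2|\cdot-y|^2$ attains its infimum over $B_1$. Then
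\[
\int_{B_1}d_v(x,t)\,dx\ge|V_t|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We use \cite[Lemma 3.3]{CC}: if $\Mm(D^2w)\le K$ in $B_\delta$ with $K\ge0$, and $\varphi$ is convex with $0\le\varphi\le w$ and $w(0)=0$, then $\varphi(z)\le CK|z|^2$ in $B_{\nu\delta}$. Here $C$ and $\nu\in(0,1)$ depend only on $n,\lambda,\Lambda$.

Fix $t$. The function $w=v+\frac t2|\cdot|^2$ satisfies $\Mm(D^2w)\le n\Lambda t$. Let $\Gamma$ be its convex envelope in $B_1$. Then $G_t^-(v)=\{w=\Gamma\}$, and $q$ is admissible in \eqref{touch} at a point $x$ of this set exactly when $q+tx\in\partial\Gamma(x)$. If $\ell_x$ is a supporting affine function of $\Gamma$ at $x\in G_t^-(v)$, the quoted lemma gives
\begin{equation}\label{c11}
0\le\Gamma(z)-\ell_x(z)\le Ct|z-x|^2\quad\text{for }|z-x|<\nu(1-|x|).
\end{equation}
So $\Gamma$ is differentiable at $x$ and the slope is unique. A slope admissible for $t$ is admissible for all larger openings, and (i) follows.

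Let $x'\in G_t^-(v)$ with $2|x'-x|<\nu(1-|x|)$. From $\ell_{x'}\le\Gamma$, $\ell_{x'}(x')\ge\ell_x(x')$ and \eqref{c11}, we get
\[
(D\Gamma(x')-D\Gamma(x))\cdot(z-x')\le Ct|z-x|^2\le4Ct|x'-x|^2\quad\text{if }|z-x'|=|x'-x|.
\]
Hence $q_v(x)=D\Gamma(x)-tx$ is locally Lipschitz on $G_t^-(v)$.

By Aleksandrov's theorem \cite[Theorem 14.25]{Vi}, at almost every point $\Gamma$ has a second order Taylor expansion and $\partial\Gamma$ is differentiable, with derivative $D^2\Gamma\ge0$. Therefore $M_v=D^2\Gamma-tI\geq -tI$ almost everywhere on $G_t^-(v)$. Since $\Gamma-\frac t2|\cdot|^2$ touches $v$ from below on this set, we also have $\Mm(M_v)\le0$ almost everywhere there. Letting $t$ run over the positive rationals gives (ii).

Finally, if the infimum defining $y\in V_t$ is attained at $x$, then $x\in G_t^-(v)$ and $y=x+q_v(x)/t$. The area formula for this map gives (iii).
\end{proof}

The next lemma shows that few vertices are lost near the boundary.

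\begin{lem}[Localization]\label{loc}
Let $u$ be a supersolution in $B_1$ with $|u|\le1$, and let $v=\min\{u,2-4|x|^2\}$. Then $v$ is a supersolution, $A_t^-(u)\cap B_{1/2}\subset A_t^-(v)$, and for all $t>0$,
\begin{align}
\int_{B_1}(1-d_v(x,t))\,dx&\le|B_1|\min\{1,8n/t\},\label{locv}\\
\int_{B_1}(1-d_u(x,t))\,dx&\le|B_1|\min\{1,2n/\sqrt t\}.\label{locu}
\end{align}
\end{lem}

\begin{proof}
Let $\phi=2-4|x|^2$. The minimum of two supersolutions is a supersolution. The inclusion holds because $v\le u$, with equality in $B_{1/2}$.

If $t>8$ and $|y|<1-8/t$, then $\phi+\frac t2|\cdot-y|^2$ has its strict minimum at $ty/(t-8)\in B_1$. Since $v\le\phi$, with equality near $\partial B_1$, the function $v+\frac t2|\cdot-y|^2$ also attains its infimum in $B_1$. Thus $|V_t|\ge(1-8/t)^n|B_1|\geq(1-8n/t)|B_1|$, and \eqref{locv} follows from Lemma \ref{meas}.

If $|y|<1-2/\sqrt t$, then $u(z)+\frac t2|z-y|^2>1\ge u(y)$ for $|z-y|>2/\sqrt t$. So $u+\frac t2|\cdot-y|^2$ attains its infimum in $B_1$, and \eqref{locu} follows in the same way.
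\end{proof}

From now on $\kappa>1$. The following is a variant of the Jacobian bound in \cite{NT3}. It allows $s<0$, which we need for solutions.

\begin{lem}[Jacobian bound]\label{jac}
Let $\Mm(M)\le0$. There are $j\in\{1,\dots,n-1\}$ and $\beta\ge0$ such that
\[
\det(I+sM)\le P_j(\beta s)
\]
for all $s\ge0$ with $I+sM\ge0$. If $\trace M\ge0$, this holds for all $s\in\R$ with $I+sM\ge0$.
\end{lem}

\begin{proof}
If $\trace M\le0$, take $\beta=0$ and use $\det(I+sM)\le(1+s\trace M/n)^n$.

Let $\trace M>0$. Then $M$ has $j$ negative eigenvalues for some $1\le j\le n-1$. Let $-b$ be their mean, and let $c$ be the mean of the remaining ones. The hypothesis says that $(n-j)c\le\kappa jb$. Hence
\[
\beta:=\frac{\trace M}{j(\kappa-1)}\in(0,b].
\]
Put $z(y)=(\trace M+jy)/(n-j)$, so that $z(b)=c$ and $z(\beta)=\alpha_j\beta$. If $I+sM\ge0$, then $1-sy\geq 0$ and $1+sz(y)\geq0$ for $y\in[\beta,b]$. The function
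\[
f(y)=(1-sy)^j(1+sz(y))^{n-j}
\]
is nonincreasing on this interval, since
\[
f'(y)=-js^2(y+z(y))(1-sy)^{j-1}(1+sz(y))^{n-j-1}.
\]
By the arithmetic-geometric mean inequality, $\det(I+sM)\le f(b)\le f(\beta)=P_j(\beta s)$.
\end{proof}

The endpoint estimates rest on an elementary observation.

\begin{lem}[One change of sign]\label{sign}
Let $g$ be bounded and continuous on $[0,\infty)$, with $g(s)=O(s)$ at $0$. Suppose that $g<0$ on $(0,r)$ and $g>0$ on $(r,\infty)$ for some $r>0$. Put $J(\e)=\int_0^\infty g(s)s^{-1-\e}ds$. Then $r^\e J(\e)$ is strictly decreasing on $(0,1)$. If $J(\e)\ge0$, then
\[
\int_0^Tg(\beta/t)\,t^{\e-1}dt\ge0\quad\text{for all }\beta\ge0,\ T>0,
\]
with strict inequality when $\beta>0$.
\end{lem}

\begin{proof}
The derivative of $r^\e J(\e)$ is $\int_0^\infty g(s)\log(r/s)(r/s)^\e s^{-1}ds<0$. The integral in the statement vanishes if $\beta=0$. Otherwise it equals $\beta^\e\int_{\rho}^\infty g(s)s^{-1-\e}ds$ with $\rho=\beta/T$. This is positive if $\rho\ge r$, and it exceeds $\beta^\e J(\e)$ if $\rho<r$.
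\end{proof}

The function $\log P_j$ is strictly concave on $(-1/\alpha_j,1)$, with $P_j(0)=1$ and $P_j'(0)=j(\kappa-1)>0$. Hence $P_j\le1$ on $(-\infty,0]$, and Lemma \ref{sign} applies to $g=1-P_j$. The corresponding integral $J_j(\e)$ tends to $+\infty$ as $\e\to0$ and to $-\infty$ as $\e\to1$. So $\e_j$ is well defined, and
\begin{equation}\label{tail}
\int_0^T(1-P_j(\beta/t))\,t^{\e-1}dt\ge0\quad\text{for }0<\e\le\e_j,\ \beta\ge0,\ T>0.
\end{equation}

\begin{lem}[Large ellipticity ratio]\label{large}
As $\kappa\to\infty$, we have $\alpha_j^{n-j}\e_j\to\frac{n!}{(n-j-1)!\,j!}$. If $n\ge3$ and $\kappa$ is large, then
\[
g_*(s):=2-P_1(s)-P_1(-s)
\]
satisfies the hypotheses of Lemma \ref{sign}, and \eqref{pstar} has a unique root $p_*\in(0,1)$. Moreover $p_*/\e_1\to2$.
\end{lem}

\begin{proof}
Uniformly on $[0,1]$, we have $P_j(s)-1=\alpha_j^{n-j}s^{n-j}(1-s)^j+O(\alpha_j^{n-j-1}s)$. Fix $\gamma>0$ and take $\e=\gamma\alpha_j^{j-n}$. Then
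\[
\e J_j(\e)=1-\e\int_0^1\frac{P_j(s)-1}{s^{1+\e}}\,ds\longrightarrow1-\gamma\frac{(n-j-1)!\,j!}{n!}.
\]
Since $J_j$ changes sign only at $\e_j$, the first assertion follows.

Let $n\ge3$ and $\alpha=\alpha_1>n$. Then
\[
\sigma_i(N_1)=\tbinom{n-1}i\alpha^i-\tbinom{n-1}{i-1}\alpha^{i-1}>0\quad\text{for }1\le i\le n-1,
\]
and $\sigma_2(N_1)>\alpha$. For $0<s\le1/\alpha$ we have $|\sigma_n(N_1)|s^n=\alpha^{n-1}s^n\le\alpha s^2$, and so
\[
g_*(s)=-2\sum_{i\ge2\text{ even}}\sigma_i(N_1)s^i<0.
\]
For $s\ge1/\alpha$ we have $g_*=2-P_1$, which changes sign exactly once by log-concavity. Thus Lemma \ref{sign} applies.

For $\e=\gamma\alpha^{1-n}$, a change of variables gives
\[
\e\int_0^\infty\frac{1-P_1(-s)}{s^{1+\e}}\,ds=\alpha^\e\Big(1+\e\int_0^1\frac{1-(1+s/\alpha)(1-s)^{n-1}}{s^{1+\e}}\,ds\Big)\longrightarrow1.
\]
Hence $\e\int_0^\infty g_*(s)s^{-1-\e}ds\to2-\gamma/(n(n-1))$. So the root $p_*$ exists for large $\kappa$, it is unique by Lemma \ref{sign}, and $\alpha^{n-1}p_*\to2n(n-1)$.
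\end{proof}

\section{Laminates}\label{lam_sec}

It is convenient to describe laminates as martingales. To \emph{split} a diagonal entry $x$ into $x'$ and $x''$, where $x'<x<x''$, means to replace it at random by $x'$ or $x''$, with the probabilities that make the mean equal to $x$.

A \emph{splitting process} is a sequence $X_0,X_1,\dots$ of random diagonal matrices with the following properties. The matrix $X_0$ is deterministic. Depending on the history $(X_0,\dots,X_l)$, either the process stops and stays equal to $X_l$ forever, or $X_{l+1}$ is obtained by splitting one entry of $X_l$. The entry and the two new values are determined by the history.

Let $\mu(X)$ be the negative of the least eigenvalue of $X$. We say that a splitting process has \emph{property $(L_\e)$} if $\mu(X_l)$ is nondecreasing, tends to infinity almost surely on the event that the process never stops, and satisfies, for some $c>0$,
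\[
\PP\big(\sup_l\mu(X_l)>t\big)\ge c\,t^{-\e}\quad\text{for all }t\ge1.
\]
We shall work in the open sets
\[
\mathcal U^-=\{M\in\mathcal S_n:\Mm(M)<0\},\qquad\mathcal U^0=\{M\in\mathcal U^-:\Mp(M)>0\}.
\]
Since the Pucci operators are monotone, each of these sets contains the segment between any two of its elements $X'\le X''$.

The following way of realizing laminates by Hessians is standard (compare \cite{AFS}). We include the proof.

\begin{lem}[Realization]\label{real}
Let $(X_l)$ be a splitting process with values in $\mathcal U$, where $\mathcal U=\mathcal U^-$ or $\mathcal U^0$. There are functions $u_l\in C^\infty(\overline B_1)$ with $D^2u_l\in\mathcal U$ everywhere, converging in $C^1(\overline B_1)$ to a function $u$, such that for all $l$ and $t>0$,
\begin{align}
|A_t^-(u_l)\cap B_{1/2}|&\ge\tfrac12|B_{1/2}|\,\PP\big(\mu(X_l)>t\big),\label{real1}\\
|A_t^-(u)\cap B_{1/2}|&\ge\tfrac12|B_{1/2}|\,\PP\big(\text{the process stops at some }X\text{ with }\mu(X)>t\big).\label{real2}
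\end{align}
\end{lem}

\begin{proof}
We construct $u_l$ inductively, together with disjoint open sets $U_h\subset B_{1/2}$ indexed by the finitely many histories $h=(X_0,\dots,X_l)$, such that $D^2u_l=X_l$ on $U_h$. We start with $u_0(z)=\frac12z\cdot X_0z$ and the set $B_{1/2}$.

If the process has stopped at $h$, we change neither $u_l$ on $U_h$ nor the set $U_h$. Otherwise, suppose that the $i$th entry $x$ is split into $x'$ and $x''$, with probabilities $\theta'$ and $\theta''$. Put $\eta=2^{-l-3}$. By mollifying a step function of mean zero and integrating twice, we find a smooth $1$-periodic function $\psi$ with $x'\le x+\psi''\le x''$. We can arrange that, in each period, $x+\psi''$ equals $x'$ and $x''$ on intervals of lengths greater than $(1-\eta)\theta'$ and $(1-\eta)\theta''$, respectively.

Choose $\zeta\in C_c^\infty(U_h)$ with $0\le\zeta\le1$, and with $\zeta=1$ on an open set of measure greater than $(1-\eta)|U_h|$. On $U_h$ put
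\[
u_{l+1}(z)=u_l(z)+m^{-2}\zeta(z)\psi(mz_i).
\]
Then
\[
D^2u_{l+1}=X_l+\zeta(z)\psi''(mz_i)\,e_i\otimes e_i+O(1/m).
\]
For large $m$ this matrix lies in $\mathcal U$, and the perturbation has $C^1$ norm at most $2^{-l}$. Also, $D^2u_{l+1}$ equals the two outcomes of the split on open subsets of $U_h$ of measures at least $(1-\eta)^2\theta'|U_h|$ and $(1-\eta)^2\theta''|U_h|$. We assign these subsets to the two extensions of $h$. Outside the sets $U_h$ we put $u_{l+1}=u_l$.

Since $\prod_{l\geq0}(1-2^{-l-3})^2\ge1/2$, we have $|U_h|\ge\frac12|B_{1/2}|\PP(h)$ for all $h$. If $\mu(X_l)>t$, then $U_h\subset A_t^-(u_l)$, which gives \eqref{real1}. If the process has stopped at $h$, then $u=u_l$ on $U_h$, which gives \eqref{real2}.
\end{proof}

To estimate the probability that a process survives, we use the function
\begin{equation}\label{H}
H_\e(X,\tau)=\sum_{i=0}^n\frac{\sigma_i(X)\,\tau^{\e-i}}{\e-i}
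=\int_0^\infty\frac{1-\det(I+sX)\chi_{\{s\le1/\tau\}}}{s^{1+\e}}\,ds,
\end{equation}
where $0<\e<1$ and $\tau>0$. It satisfies
\begin{equation}\label{Hprop}
H_\e(X,\tau)=\tau^\e H_\e(X/\tau,1),\qquad\partial_\tau H_\e(X,\tau)=\tau^{\e-1}\det(I+X/\tau).
\end{equation}
For fixed $\tau$, it is symmetric in the entries of a diagonal matrix $X$ and affine in each of them. So a split preserves the expectations of $H_\e(X,\tau)$ and $H_\e(-X,\tau)$.

In the next two proofs, $k_0\geq2$ is a large integer, and the constants $C$ depend only on $n$ and $\kappa$.

\begin{lem}[Laminates for supersolutions]\label{lam1}
For each $1\le j\le n-1$ there is a splitting process with values in $\mathcal U^-$ which has property $(L_{\e_j})$.
\end{lem}

\begin{proof}
Write $\alpha=\alpha_j$ and $\e=\e_j$.

{\it Step 1: The process.} Start from $X_0=-k_0I$ and proceed in rounds $k=k_0,k_0+1,\dots$. At the beginning of round $k$, all entries belong to $\{-k,\alpha k\}$. During the round, split the $n$ entries, one after another, into $-(k+1)$ and $\alpha(k+1)$. Stop as soon as the number of negative entries equals $j$.

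A split changes the number of negative entries by at most one, so this number is always at least $j$. Hence every matrix $X$ occurring in round $k$ satisfies
\begin{equation}\label{cone1}
\Mm(X)\le\lambda(n-j)\alpha(k+1)-\Lambda jk=\Lambda j<n\Lambda.
\end{equation}
Moreover $\mu(X_l)$ is nondecreasing, and it equals $k+1$ when round $k$ has been completed.

{\it Step 2: The probability of survival.} Let $\pi_k$ be the probability that round $k$ is completed without stopping. We follow the quantity $H_\e(X,\tau)$. Here $\tau=k_0$ initially, and $\tau$ is raised from $k$ to $k+1$ at the beginning of round $k$ if the process has not stopped. At that moment $X\ge-kI$, so by \eqref{Hprop} raising $\tau$ does not decrease $H_\e$. The splits preserve its expectation. Therefore, at the end of each round, its expectation is at least
\[
H_\e(-k_0I,k_0)=k_0^\e\int_0^\infty\frac{1-(1-s)_+^n}{s^{1+\e}}\,ds\ge k_0^\e.
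\]
If the process stops in round $m$, then $X/(m+1)$ is within $C/m$ of a permutation of $N_j$. Since $H_\e(N_j,1)=0$ by \eqref{ej}, we get
\[
H_\e(X,m+1)\le Cm^{\e-1}\le Ck_0^{\e-1}.
\]
If it completes round $k$ without stopping, then $H_\e(X,k+1)\le Ck^\e$. Thus
\[
k_0^\e\le Ck_0^{\e-1}+Ck^\e\pi_k\quad\text{for all }k\ge k_0.
\]
Fixing $k_0\ge2C$, we obtain $\pi_k\ge ck^{-\e}$. This proves $(L_\e)$.

The shifted process $X_l-\kappa I$ also has property $(L_\e)$. It takes values in $\mathcal U^-$, by \eqref{cone1} and the inequality $\Mm(X-\kappa I)\le\Mm(X)-n\Lambda$.
\end{proof}

The process above passes through negative definite matrices, which is not allowed for solutions. In the next construction, we enlarge the positive and the negative entries separately, and always keep an entry of each sign.

\begin{lem}[Laminates for solutions]\label{lam2}
If $n\ge3$ and $\kappa$ is large, there is a splitting process with values in $\mathcal U^0$ which has property $(L_{p_*})$.
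\end{lem}

\begin{proof}
Write $\alpha=\alpha_1=\kappa/(n-1)>2$ and $p=p_*$.

{\it Step 1: The process.} For a diagonal matrix $X$, let $-b$ and $c$ be its least and greatest entries. Our matrices will have the following properties:
\begin{enumerate}
\item[(a)] the entries are nonzero integers, and entries of the same sign differ by at most $1$;
\item[(b)] $b,c\ge k_0$, $c<\alpha b$ and $b<\alpha c$.
\end{enumerate}
By (b), $\Mm(X)\le\lambda(n-1)c-\Lambda b<0$, and similarly $\Mp(X)>0$. So these matrices lie in $\mathcal U^0$.

Start from $X_0=k_0Y$, where $Y=\diag(-1,1,\dots,1)$. Call the positive sign \emph{active} if there is only one negative entry, or if there are at least two entries of each sign and $c\le b$. Otherwise call the negative sign active. Since $n\ge3$, at least two entries have the active sign. The rule is as follows.
\begin{itemize}
\item If the positive sign is active, stop if $c+1\ge\alpha b$. Otherwise split the first smallest positive entry $x$ into $-b$ and $x+1$.
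\item If the negative sign is active, stop if $b+1\ge\alpha c$. Otherwise split the first largest negative entry $x$ into $x-1$ and $c$.
\end{itemize}
Properties (a) and (b) are preserved. Because at least two entries have the active sign, neither $b$ nor $c$ ever decreases. At each step, $b+c$ increases by at most $1$.

The outcome $x\pm1$ has probability at least $1/2$. If it occurs $n$ times in a row, then $b+c$ increases, since such an outcome does not change the active sign unless it changes $b+c$. Hence $b+c\to\infty$ almost surely on the event that the process never stops. By (b), the same is true of $b=\mu(X)$.

{\it Step 2: The probability of survival.} Put
\[
F(X)=H_p(X,b)+H_p(-X,c).
\]
Then $F(-X)=F(X)$, and $|F(X)|\le Cb^p$ by (b). By Lemma \ref{large}, $p\to0$ as $\kappa\to\infty$. From \eqref{H} we have $H_p(Y,1)+H_p(-Y,1)=2/p+O(1)$, where the error is bounded in terms of $n$ only. So $F(X_0)\ge k_0^p$ if $\kappa$ is large.

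Suppose that the process stops with the positive sign active. Then $c\ge\alpha b-1>b$, so there is exactly one negative entry. The positive entries lie in $[\alpha b-2,\alpha b)$. Thus, up to a permutation, $(X/b,c/b)$ is within $C/b$ of $(N_1,\alpha)$. By \eqref{H} and \eqref{pstar},
\[
H_p(N_1,1)+H_p(-N_1,\alpha)=0.
\]
It follows that $F(X)\le Cb^{p-1}\le Ck_0^{p-1}$. By symmetry, $F(X)\le Ck_0^{p-1}$ also when the process stops with the negative sign active.

With $b$ and $c$ frozen, a split preserves the expectation of $F$. If the split raises $c$ to $c+1$, then updating $c$ changes $F$ by
\[
\int_c^{c+1}\tau^{p-1}\det(I-X/\tau)\,d\tau,
\]
where $X$ is the new matrix. One factor of this determinant is $1-(c+1)/\tau=O(1/c)$, and the others are bounded. So the change is at least $-Cc^{p-2}$. The same applies to $b$. Each value of $b$ or $c$ is raised at most once. Hence, along any trajectory, these changes add up to at least $-Ck_0^{p-1}$.

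Let $t\ge k_0$, and run the process until it stops or until $b>t$. By Step 1 this takes a finite time almost surely, and $|F|\le Ct^p$ up to that time. By bounded convergence,
\[
k_0^p-Ck_0^{p-1}\le Ck_0^{p-1}+Ct^p\,\PP\big(\sup_l\mu(X_l)>t\big).
\]
Fixing $k_0$ large, we obtain $(L_p)$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sol}}\label{pf_sec}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\e=\e_*$.

{\it Step 1: The estimates.} Let $v$ be a bounded supersolution in $B_1$ and let $T>0$. We claim that for almost every $x\in B_1$,
\begin{equation}\label{key}
\int_0^T(1-d_v(x,t))\,t^{\e-1}dt\ge\frac{T^\e}\e\chi_{A_T^-(v)}(x).
\end{equation}
If $x\in A_T^-(v)$, then $d_v(x,t)=0$ for $t\le T$, and equality holds. For almost every other $x$, Lemmas \ref{meas} and \ref{jac} give $j$ and $\beta$ such that $d_v(x,t)\le P_j(\beta/t)$ for all $t>0$. Since $\e\le\e_j$, \eqref{key} follows from \eqref{tail}. The same bound shows that $d_v$ is bounded, so we may use Fubini's theorem.

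Now let $u$ be as in (i). By homogeneity we may assume that $\sup_{B_1}|u|=1$. Take $v$ as in Lemma \ref{loc}. Integrating \eqref{key} over $B_1$ and using \eqref{locv}, we get
\[
\frac{T^\e}\e|A_T^-(u)\cap B_{1/2}|\le|B_1|\int_0^\infty\min\{1,8n/t\}\,t^{\e-1}dt=\frac{|B_1|(8n)^\e}{\e(1-\e)}.
\]
If $\e<1/2$, we can instead take $v=u$ and use \eqref{locu}. This gives
\[
\frac{T^\e}\e|A_T^-(u)|\le|B_1|\int_0^\infty\min\{1,2n/\sqrt t\}\,t^{\e-1}dt=\frac{|B_1|(4n^2)^\e}{\e(1-2\e)}.
\]
Part (i) is proved.

{\it Step 2: The examples.} Choose $j$ with $\e_j=\e_*$. Let $(X_l)$ be the process of Lemma \ref{lam1}, and let $u_l$ and $u$ be given by Lemma \ref{real}. The function $u$ is a supersolution, being a uniform limit of supersolutions.

The $u_l$ are uniformly bounded. So \eqref{real1} and part (i) show that $\PP(\sup_l\mu(X_l)>t)\to0$ as $t\to\infty$. By property $(L_\e)$, the process therefore stops almost surely. Now \eqref{real2} gives
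\[
|A_t^-(u)\cap B_{1/2}|\ge\tfrac12|B_{1/2}|\,\PP\big(\sup_l\mu(X_l)>t\big)\ge c\,t^{-\e}\quad\text{for }t\ge1,
\]
which is (ii).

Finally, \eqref{real1} also gives
\[
\liminf_{l\to\infty}|A_t^-(u_l)\cap B_{1/2}|\ge c\,t^{-\e}\quad\text{for }t\ge1.
\]
So \eqref{w2e} cannot hold for all the $u_l$ with an exponent larger than $\e_*$. Since $\Mm(D^2u_l)<0$, every point has a neighborhood in which $\trace(AD^2u_l)<0$ for some constant matrix $\lambda I\le A\le\Lambda I$. A partition of unity gives a smooth matrix field with the same properties.
\end{proof}

\begin{rem}\label{laplace}
Lemmas \ref{meas} and \ref{loc} also hold for $\kappa=1$. In this case $\trace M_v\le0$, so $d_v(\cdot,t)\le\chi_{G_t^-(v)}$, and \eqref{locv} gives \eqref{w2e} with $\e=1$. This is optimal by the examples in \cite{ASS}.
\end{rem}

\begin{proof}[Proof of Corollary \ref{values}]
The values in (i) come from solving \eqref{ej}, which is done in \cite{NT3}. By Lemma \ref{large}, $\e_j$ has order $\kappa^{j-n}$. So for large $\kappa$ we have $\e_*=\e_1\sim n(n-1)\alpha_1^{1-n}$, which is (ii).

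For (iii), let
\[
D_j=\max_{[0,1]}P_j=\Big(1+\frac jn(\kappa-1)\Big)^n\kappa^{-j}.
\]
The maximum is attained at $s=(n-j)(\kappa-1)/(n\kappa)$. By Markov's inequality for polynomials, $|P_j'|\le L:=2n^2D_j$ on $[0,1]$. Thus \eqref{ej} gives
\[
\frac1{\e_j}=\int_0^1\frac{P_j(s)-1}{s^{1+\e_j}}\,ds\le\frac{L}{1-\e_j}.
\]
Next, let $r\in(0,1)$ satisfy $P_j(r)=1$. By \eqref{ej} again,
\[
\frac{r^{-\e_j}}{\e_j}\ge\int_0^r\frac{P_j(s)-1}{s^{1+\e_j}}\,ds\ge r^{-\e_j}\int_0^r(P_j(s)-1)\,ds\ge r^{-\e_j}\frac{(D_j-1)^2}L.
\]
Together, these inequalities give
\[
\frac{(D_j-1)^2}{2n^2D_j}\le\frac1{\e_j}\le1+2n^2D_j.
\]
As $n\to\infty$, $\max_jD_j^{1/n}$ tends to $\max_{0\le\theta\le1}(1+\theta(\kappa-1))\kappa^{-\theta}>1$. This maximum is attained at $\theta=\frac1{\log\kappa}-\frac1{\kappa-1}$, and its value is the one stated in (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sol}]
The assertions about $p=p_*$ follow from Lemma \ref{large}. We choose $\kappa_0(n)$ so that, for $\kappa\ge\kappa_0(n)$, Lemmas \ref{large} and \ref{lam2} apply, $p<1/2$, and $p\le\e_j$ for all $j\ge2$. For $\beta\ge0$ and $T>0$, we then have
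\begin{equation}\label{tail2}
\int_0^T\big(2-P_j(\beta/t)-P_j(-\beta/t)\big)\,t^{p-1}dt\ge0\quad\text{for }1\le j\le n-1.
\end{equation}
For $j=1$ this is Lemma \ref{sign} applied to $g_*$, and the inequality is strict if $\beta>0$. For $j\ge2$ it follows from \eqref{tail} and $P_j(-\beta/t)\le1$.

{\it Step 1: The estimate.} Let $u$ be a solution with $\sup_{B_1}|u|=1$. Fix $T>0$, and put
\[
E=A_T^-(u)\cup A_T^-(-u),\qquad W(x)=\int_0^T\big(2-d_u(x,t)-d_{-u}(x,t)\big)\,t^{p-1}dt.
\]

{\bf Claim 1.} $W\ge0$ almost everywhere on $B_1\setminus E$.

On this set $u$ is touched by paraboloids from both sides, so $q_{-u}=-q_u$. Hence $M_{-u}=-M_u$ almost everywhere there. At such a point $x$, one of the matrices $\pm M_u(x)$ has nonnegative trace. Applying Lemma \ref{jac} to that matrix, we find $j$ and $\beta$ such that
\[
d_u(x,t)+d_{-u}(x,t)\le P_j(\beta/t)+P_j(-\beta/t)\quad\text{for all }t>0.
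\]
The claim follows from \eqref{tail2}.

{\bf Claim 2.} $W\ge c_0T^p$ almost everywhere on $E$, where $c_0=c_0(n,\kappa)>0$.

By symmetry, let $x\in A_T^-(u)$, so that $d_u(x,t)=0$ for $t\le T$. For almost every such $x$, Lemma \ref{jac} gives $j$ and $\beta$ with $d_{-u}(x,t)\le P_j(\beta/t)$ for all $t>0$. Hence $W(x)\ge T^pw_j(\beta/T)$, where
\[
w_j(\rho)=\int_0^1(2-P_j(\rho/t))\,t^{p-1}dt.
\]
For $j\ge2$, \eqref{tail} gives $w_j\ge1/p$. The function $w_1$ is continuous on $[0,\infty)$, with $w_1(0)=1/p$ and $w_1(\rho)=2/p$ for $\rho\ge1$. It is positive for $\rho>0$ by the strict inequality in \eqref{tail2}. So $\inf w_1>0$, and the claim is proved.

The two claims and \eqref{locu}, applied to $u$ and to $-u$, give
\[
c_0T^p|E|\le\int_{B_1}W\,dx\le\frac{2|B_1|(4n^2)^p}{p(1-2p)}.
\]
This proves (i).

{\it Step 2: The examples.} We repeat Step 2 of the proof of Theorem \ref{main}, with Lemma \ref{lam2} in place of Lemma \ref{lam1}. Now $D^2u_l\in\mathcal U^0$, so the limit $u$ is a solution, and we obtain (ii). The smooth functions $u_l$ again rule out every larger exponent. By a partition of unity, there are smooth matrix fields $\lambda I\le A_\pm\le\Lambda I$ with
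\[
\trace(A_-D^2u_l)<0<\trace(A_+D^2u_l).
\]
At each point, a unique convex combination $A$ of $A_-$ and $A_+$ satisfies $\trace(AD^2u_l)=0$, and it depends smoothly on the point.
\end{proof}

\end{document}
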